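\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Theo}{Theorem}
\newtheorem{Coro}[Theo]{Corollary}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemm}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{nota}[subsection]{Notations}

\def\G{{\mathcal G}}
\def\D{{\mathcal D}}
\def\I{{\mathcal I}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\La{\Lambda}
\def\Ga{\Gamma}
\def\Hom{{\rm Hom}}
\def\Aff{{\rm Aff}}
\def\Aut{{\rm Aut}}
\def\ord{{\rm ord}}
\def\dv{{\rm div}}
\def\perf{{\rm perf}}
\def\step#1{\medskip\noindent{\em Step #1.}}

\title[Embeddings of function fields]{Reconstruction of embeddings of function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

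\begin{abstract}
We classify the open homomorphisms between abelianized Galois groups of
function fields that preserve commuting pairs, over uncountable
algebraically closed fields. With finite coefficients, the classification
fails over every countable algebraically closed field.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $\ell$ be a prime and let $\La$ be $\Z_\ell$ or $\Z/\ell^n$.
Let $K/k$ and $L/l$ be function fields of positive dimension over
algebraically closed fields of characteristic $\neq\ell$. No relation between
$k$ and $l$ is assumed. After a choice of roots of unity, Kummer theory identifies
$$
\G^a_K:=\Hom(K^*,\La)
$$
with the abelianized pro-$\ell$ Galois group of $K$, or with its reduction
modulo $\ell^n$. Two elements $\gamma,\gamma'\in\G^a_K$ form a {\em commuting pair} if
$$
\gamma(f)\gamma'(1-f)=\gamma(1-f)\gamma'(f)\quad\text{for all } f\in K\setminus\{0,1\}.
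$$
For $\La=\Z_\ell$ this says that their lifts to the abelian-by-central
quotient of the pro-$\ell$ Galois group commute (see \cite{T17}). The maximal
noncyclic $\La$-submodules in which all pairs commute form the {\em fan} $\Sigma_K$.
A {\em morphism of fans} is a continuous homomorphism
$$
\Psi\,:\,\G^a_L\to\G^a_K
$$
that takes commuting pairs to commuting pairs. Equivalently, the image of each
$\sigma\in\Sigma_L$ is cyclic or lies in a member of $\Sigma_K$.
There are two evident sources of such morphisms. We call $\Psi$
\begin{itemize}
\item {\em geometric} if $\Psi(\gamma)=\epsilon\cdot\gamma\circ\iota$ for a field
embedding $\iota:K\to L$ and a unit $\epsilon\in\La^*$;
\item {\em degenerate} if it factors through $\G^a_F$ for a {\em curve subfield}
$F\subset L$, that is, a subfield of transcendence degree one over $l$ which is
algebraically closed in $L$.
\end{itemize}

\begin{Theo}
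\label{thm:main}
Let $\Psi:\G^a_L\to\G^a_K$ be an open morphism of fans.
Assume one of the following:
\begin{itemize}
\item[(a)] $k$ is uncountable;
\item[(b)] $k$ is an algebraic closure of a finite field, $K$ and $L$ have
dimension two, and $\Psi$ has finite kernel;
\item[(c)] $\La=\Z_\ell$, and the dual of $\Psi$ maps $K^*$ into the image of
$L^*\otimes\Z_\ell$ in $\varprojlim L^*/(L^*)^{\ell^m}$.
\end{itemize}
Then $\Psi$ is degenerate or geometric. If it is not degenerate, then
$\iota$ is unique up to a power of Frobenius. In case {\rm (b)}, $\Psi$ is
geometric and $L$ is a finite purely inseparable extension of $\iota(K)$.
\end{Theo}

For finite $\La$, hypothesis (a) marks the exact range in which all open
morphisms are of these two kinds. Even injectivity on Milnor $K_2$, up to a
finite kernel, cannot replace it.

\begin{Theo}
\label{thm:wild}
Let $\La=\Z/\ell^n$, let $k$ be countable, and let $K$ and $L$ have dimension
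$\ge2$. Then there is a surjective morphism of fans $\G^a_L\to\G^a_K$ that is neither
degenerate nor geometric. Its dual induces a homomorphism
$K_2(K)/\ell^n\to K_2(L)/\ell^n$ with finite kernel.
\end{Theo}

Theorem~\ref{thm:main} also describes the open homomorphisms of absolute Galois groups.

\begin{Coro}
\label{coro:abs}
Let $k$ be uncountable. Every continuous open homomorphism
$\Theta:G_L\to G_K$ factors through $G_F$ for a curve subfield $F\subset L$, or
is induced by a field embedding $\iota:K^{\rm sep}\to L^{\rm sep}$, in the sense that
$g\circ\iota=\iota\circ\Theta(g)$ for all $g\in G_L$.
\end{Coro}

The reconstruction of fields from fans was proposed by Bogomolov \cite{Bo}.
For {\em isomorphisms}, with $\La=\Z_\ell$ and over algebraic closures of finite
fields, it was achieved for surfaces in \cite{BT08} and in higher dimensions in
\cite{BT11} and \cite{P12a}. Topaz \cite{T16} treated $\La=\Z/\ell$ in dimension $\ge5$,
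given additional data. The recent preprints \cite{O1} and \cite{O2} prove the
isomorphism statement over all algebraically closed fields, for $\Z_\ell$ and
$\Z/\ell$ respectively, assuming compatibility with the full commutator pairing or with the
product into $K_2/\ell$. Case (b) contains the theorem of \cite{BT08}. It allows finite
coefficients, and commutation need only be preserved in one direction.

For {\em homomorphisms}, Pop \cite{P03} pointed out that maps through the Galois
group of a curve rule out a naive statement. In \cite{P12b} he reconstructed
embeddings from pro-$\ell$ homomorphisms which are already known to respect
decomposition graphs and rational quotients. By Theorem~\ref{thm:main},
for uncountable $k$ such data are unnecessary, and Pop's examples are the only obstruction.
Homomorphisms of the uncompleted groups $K^*/k^*$ are studied in \cite{BT09} and \cite{BRT}.

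All three cases of Theorem~\ref{thm:main} follow from a necessary and sufficient
condition valid for every $k$ and $\La$ (Theorem~\ref{thm:crit}).
One question is left open. For $\La=\Z_\ell$ and countable $k$, we do not know whether
the classification holds without (b) or (c).

The incidence argument in Proposition~\ref{prop:curve} is taken from \cite{O1} and \cite{O2}.
So is the use of Hurwitz' formula in Section~\ref{sect:surf}, which goes back to
\cite[Section 6]{BT11}. The addition law is also used in \cite{O2} to compare
different pencils, and Lemma~\ref{lemm:rigid} is a variant of the method of rigid
elements \cite{AEJ}. The proofs in \cite{O1} and \cite{O2} use the inverse isomorphism to match
valuations, curve subfields and points. A homomorphism gives no such
bijections, and Sections~\ref{sect:local} and~\ref{sect:aff} take their place.

\section{Algebra and geometry of function fields}
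\label{sect:basic}

This section contains the facts about varieties that are needed later.

\begin{nota}
``Almost all'' means all but finitely many. Varieties are integral, and their points are
closed points. The letter $N$ stands for the order of a nonzero finite quotient
of $\La$, and $p$ for the characteristic exponent of $l$. For a field $M$ we write
$M^*/N=M^*/(M^*)^N$ additively, and $M^\perf$ is the perfect closure.
The {\em support} of a class in $L^*/N$ on a normal model of $L$ is the support
of its divisor modulo $N$.

Divisorial valuations $w$ of $L$ are trivial on $l$ and have value group $\Z$. The residue
field is denoted by $Lw$, and $w_D$ is the valuation of a prime divisor $D$. We choose a
uniformizer $t$ and write $h|_w$ for the residue of $ht^{-w(h)}$. Its class in $Lw^*/N$ does not
depend on $t$ if $N$ divides $w(h)$.
\end{nota}

The following standard facts, and their analogues for $K$, are used without further comment.
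\begin{itemize}
\item The group $L^*/l^*$ is free abelian. On a normal model $Y$, only finitely many
classes have empty support, since $H^1(Y_{\rm sm},\mu_N)$ is finite.
\item For function fields $M_0\subset M$ over $l$, the map $M_0^*/N\to M^*/N$ has finite
kernel. It is injective if $M_0$ is algebraically closed in $M$.
\item If $F\subset L$ is a curve subfield, then $L/F$ is regular.
\item Let $Z\to T$ be a dominant morphism of varieties over $l$. Over a dense open
subset of $T$, the multiplicities of the components of the fibers are powers of $p$, hence
prime to $\ell$, and the fibers are integral if $l(Z)/l(T)$ is regular
\cite[4.7, 9.7, 9.8]{EGA}.
\end{itemize}
We also need Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jo}: if a morphism from a variety to a
projective space has image of dimension $\ge2$, then the preimage of a general hyperplane is irreducible.
Applied to lines in the plane, it gives the following.

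\begin{lemm}
\label{lemm:bertini}
Let $M/l$ be a function field and let $s,t\in M$ be algebraically independent over $l$. For almost all
$c\in l$, the algebraic closure of $l(s+ct)$ in $M$ is purely inseparable over $l(s+ct)$.
\end{lemm}

\begin{lemm}
\label{lemm:fibers}
Let $Z\to T$ be a dominant morphism with $l(Z)/l(T)$ regular, and let $h\in l(Z)^*$.
\begin{itemize}
\item[(1)] If $h|_{Z_t}$ is an $N$-th power for a dense set of points $t$, then
$h\in l(T)^*\,(l(Z)^*)^N$.
\item[(2)] Conversely, let $h\in l(T)^*\,(l(Z)^*)^N$. Assume that $T$ is smooth, that $Z_t$ is integral,
and that at the generic point of $Z_t$ the morphism is smooth and $h$ is a unit. Then
$h|_{Z_t}$ is an $N$-th power.
\end{itemize}
\end{lemm}

\begin{proof}
(1) Let $N=\ell$. If $h\notin l(T)^*(l(Z)^*)^\ell$, then $l(Z)(h^{1/\ell})$ is regular over
$l(T)$ by Kummer theory. The general fiber of the corresponding cover is then integral, which contradicts the hypothesis.
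For general $N$, write $h=gh_1^\ell$ with $g\in l(T)^*$. Then $h_1$ is an $(N/\ell)$-th power on a dense set of
fibers, and we conclude by induction.

(2) Write $h=gu^N$ with $g\in l(T)^*$. A smooth morphism pulls prime divisors back to reduced divisors, so
$\dv(g)$ is divisible by $N$ near $t$. We may therefore assume that $g$ is a unit at $t$. Then
$h|_{Z_t}=g(t)\,(u|_{Z_t})^N$.
\end{proof}

\begin{lemm}
\label{lemm:two}
For distinct curve subfields $F,F'\subset L$, the intersection of $F^*/\ell$ and $F'^*/\ell$
in $L^*/\ell$ is finite.
\end{lemm}

\begin{proof}
The fields $F$ and $F'$ are algebraically independent over $l$. So there is a divisorial
valuation $w$ that is nontrivial on $F$ and trivial on $F'$. The map $h\mapsto(w(h),h|_w)$
has finite image on $F^*/\ell$ and finite kernel on $F'^*/\ell$.
\end{proof}

For a smooth projective curve $C$, elements of $l(C)^\perf$ define functions
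$C(l)\to\P^1(l)$. An $l$-isomorphism $l(C')^\perf\to l(C)^\perf$ defines a bijection
$C(l)\to C'(l)$, which we call a {\em perfect isomorphism}. It is determined by
its values on any infinite set. It maps $l(C')$ onto $l(C)^{p^j}$ for some $j\in\Z$,
because purely inseparable extensions of function fields of curves are given by powers of Frobenius.
In particular, the group of perfect automorphisms of $C$ is an extension of a subgroup of $\Z$ by $\Aut(C)$.

\begin{lemm}
\label{lemm:graph}
Let $\Ga\subset C\times C'$ be a closed curve whose components dominate both factors.
If each projection has infinitely many fibers consisting of one point, then
$\Ga$ is the graph of a perfect isomorphism.
\end{lemm}

\begin{proof}
The curve is irreducible, and both projections have separable degree one.
\end{proof}

\section{Duality}
\label{sect:dual}

Here we translate the hypothesis on $\Psi$ into a relation between divisors.

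\begin{nota}
Except in Section~\ref{sect:wild}, $\Psi$ is an open morphism of fans.
It is dual to a compatible system of homomorphisms
$$
\phi_N\,:\,K^*\to L^*/N,\qquad \Psi(\gamma)(f)\equiv\gamma(\phi_N(f)) \pmod N,
$$
which are trivial on $k^*$. We put $\phi=\phi_\ell$. Since $\Psi$ has finite cokernel,
$\phi$ has finite kernel on $K^*/\ell$. Hence it has finite kernel on $k(x)^*/\ell$ for each $x\in K\setminus k$.
The morphism $\Psi$ factors through $\G^a_F$ if and only if $\phi_N(K^*)\subset F^*/N$ for all $N$.
\end{nota}

\begin{lemm}
Let $w$ be a divisorial valuation of $L$, and let $f,g\in K^*$.
Assume that $f+g=1$, or that $f,g\in k(x)$ for some $x\in K$. Then
\begin{equation}
\label{eqn:res}
w(\phi_N f)\cdot(\phi_N g)|_w=w(\phi_N g)\cdot(\phi_N f)|_w\quad\text{in } Lw^*/N.
\end{equation}
\end{lemm}

\begin{proof}
For $\chi\in\Hom(Lw^*,\La)$, the characters $w$ and $h\mapsto\chi(h|_w)$ form a commuting pair.
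Indeed, either $w$ vanishes on $h$ and $1-h$, or one of $h$, $1-h$, $1-h^{-1}$ is a principal unit.
Their images under $\Psi$ commute as well, and the characters $\chi$ separate $Lw^*/N$.
This proves \eqref{eqn:res} when $f+g=1$.

The difference of the two sides is bilinear and alternating in $(f,g)$.
The group $k(x)^*/k^*$ is generated by the elements $x-a$, and
$\frac{x-a}{b-a}+\frac{x-b}{a-b}=1$ for $a\neq b$. This gives the second case.
\end{proof}

\section{Curve subfields}
\label{sect:curves}

We now determine when $\phi$ maps $k(x)^*$ into a curve subfield.

\begin{defn}
Let $Y$ be a normal projective model of $L$ with an ample line bundle, and let $x\in K\setminus k$.
Let $S_x$ be the set of prime divisors of $Y$ lying in the support of some class in $\phi(k(x)^*)$.
We call $\Psi$ {\em bounded} if, for every $x$, there is a model $Y$ on which $S_x$ contains
infinitely many divisors of bounded degree.
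\end{defn}

The group $\phi(k(x)^*)$ has the cardinality of $k$, and only finitely many classes have a given support.
So $S_x$ also has the cardinality of $k$.

\begin{prop}
\label{prop:curve}
If $S_x$ contains infinitely many divisors of bounded degree, then there is a unique curve subfield
$F_x\subset L$ with $\phi(k(x)^*)\subset F_x^*/\ell$. Conversely, if such a subfield exists, then on every model $Y$
the degrees of all members of $S_x$ are bounded.
\end{prop}

\begin{proof}
For the converse, choose $s\in F_x\setminus l$. Each member of $S_x$ is a component of
$\dv(s-c)$ for some $c\in l$, which bounds its degree. Uniqueness follows from Lemma~\ref{lemm:two}.

To prove existence, we may assume $\dim Y\ge2$. Put $A=\phi(k(x)^*)$. By \eqref{eqn:res}, each
$h\in A$ restricts to an $\ell$-th power on almost all $D\in S_x$.
Prime divisors of bounded degree lie in a part of finite type of the Hilbert scheme of $Y$.
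Take a positive-dimensional component of the closure of the given set there, and shrink it.
We obtain a smooth variety $T$ and a flat family $Z\subset Y\times T$ of pairwise distinct prime divisors $Z_t$,
with $Z_t\in S_x$ for a dense set of $t$. By the two parts of Lemma~\ref{lemm:fibers}, each $h\in A$
is an $\ell$-th power on $Z_t$ for almost all $t\in T$. This property persists when $T$ is replaced by
a smooth curve in it, and we make this replacement.

Now $l(Z)$ is a finite extension of $L$. Let $M$ be its normal closure, $G=\Aut(M/L)$, and $E$ the algebraic closure
of $l(T)$ in $M$. By Lemma~\ref{lemm:fibers}, the image of $A$ in $M^*/\ell$ lies in $E^*/\ell$.
This image is infinite and fixed by $G$, so Lemma~\ref{lemm:two} shows that $E$ is stable under $G$.
Since $M^G/L$ is purely inseparable, $F:=E\cap L$ is a curve subfield of $L$.

The valuation of $L$ along $Z_t$ has an extension to $M$ that is nontrivial on $l(T)$. It is therefore nontrivial on $F$.
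Thus almost all $Z_t$ are fibers of the rational map from $Y$ to the curve with function field $F$.
A last application of Lemma~\ref{lemm:fibers} gives $A\subset F^*/\ell$.
\end{proof}

\begin{lemm}
\label{lemm:levels}
If $F_x$ exists, then $\phi_N(k(x)^*)\subset F_x^*/N$ for every $N$.
\end{lemm}

\begin{proof}
Let $f\in k(x)^*$. For $D\in S_x$ there is a $g\in k(x)^*$ such that $w_D(\phi_N g)$ is a unit.
By \eqref{eqn:res}, $\phi_N(f)$ restricts trivially to almost all $D\in S_x$. Almost all of these divisors are fibers of
the map to the curve with function field $F_x$, so Lemma~\ref{lemm:fibers} applies.
\end{proof}

\begin{lemm}
\label{lemm:ac}
In cases {\rm (a)} and {\rm (c)} of Theorem~\ref{thm:main}, $\Psi$ is bounded.
\end{lemm}

\begin{proof}
In case (a), $S_x$ is uncountable, so infinitely many of its members have the same degree.

In case (c), choose $f\in k(x)^*$ with $\phi(f)\neq0$. Write the image of $f$ as a finite sum
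$\sum\lambda_ih_i$, with $h_i\in L\setminus l$ and with $\lambda_i\in\Z_\ell$ linearly independent over $\Z$.
For almost all $D\in S_x$, the $h_i$ are units along $D$, and \eqref{eqn:res} gives
$\sum\lambda_i\,h_i|_D=0$ in $l(D)^*/N$ for all $N$. Hence $h_1|_D$ has order zero at every divisorial valuation
of $l(D)$, so it is a constant $c$. Then $D$ is a component of $\dv(h_1-c)$ and has bounded degree.
\end{proof}

\section{Local analysis}
\label{sect:local}

In this section and the next, $\Psi$ is bounded. We write $C_x$ for the smooth projective curve with
function field $F_x$. The first lemma uses one pencil to find principal units along the fibers of another.

\begin{lemm}
\label{lemm:rigid}
Let $y\in K\setminus k$, and let $w$ be a divisorial valuation of $L$ that is trivial on $F_y$.
Let $u\in K^*$ satisfy $w(\phi u)\neq0$. Then, after replacing $u$ by $u^{-1}$ if necessary,
$$
w(\phi(1-ug))=0\quad\text{and}\quad \phi(1-ug)|_w=0\qquad\text{for all } g\in k(y)^*.
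$$
\end{lemm}

\begin{proof}
Put $\alpha(f)=w(\phi f)$ and $\beta(f)=\phi(f)|_w$. On $k(y)^*/\ell$, the map $\alpha$ is zero and $\beta$ has finite kernel.
We may rescale $\alpha$, and subtract from $\beta$ the product of $\alpha$ with a fixed class.
This affects neither \eqref{eqn:res} nor the conclusion. So we assume $\alpha(u)=1$ and $\beta(u)=0$.

Put $j(g)=\alpha(1-ug)$. Then \eqref{eqn:res} gives $\beta(1-ug)=j(g)\beta(g)$. For $h\in k(y)\setminus k$, apply
\eqref{eqn:res} to the two summands of
$$
\frac{1-ugh}{1-h}+\frac{-h(1-ug)}{1-h}=1.
$$
With $j=j(g)$ and $j'=j(gh)$, the result is
$$
j'(1-j)\,\beta(h)+(j-j')\,\beta(1-h)=0.
$$
Call $h$ {\em free} if $\beta(h)$ and $\beta(1-h)$ are linearly independent. For free $h$ we get
$j(g)=j(gh)\in\{0,1\}$.

Let $B\subset\P^1(k)$ be the finite union of the supports of the classes in $k(y)^*/\ell$ killed by $\beta$.
A function $h$ of degree one is free if two of the three points where it equals $0$, $1$, $\infty$ lie outside $B$.
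So if $h$ has degree one and its pole is outside $B$, then $ch$ is free for almost all $c\in k^*$.
It follows that free elements generate $k(y)^*$. Therefore $j$ is constant, with value $0$ or $1$.
If $j=0$ we are done. If $j=1$, then $\alpha$ and $\beta$ vanish on $1-u^{-1}g^{-1}=-(1-ug)/(ug)$.
\end{proof}

\begin{defn}
For $a\in\P^1(k)$, let $T_x(a)$ be the set of points $P\in C_x$ such that the restriction of $\ord_P\circ\phi$ to $k(x)^*$
is a nonzero multiple of the order at $x=a$, modulo $\ell$. These sets are finite and pairwise disjoint.
\end{defn}

\begin{nota}
\label{nota:U}
Let $x,y\in K\setminus k$ satisfy $F_x\neq F_y$. Put $C_1=C_x$ and $C_2=C_y$. Choose a smooth model $U$ of $L$ with a morphism
$$
q=(q_1,q_2)\,:\,U\to C_1\times C_2,
$$
small enough that
\begin{itemize}
\item $q$ is flat, and the components of its fibers have multiplicities prime to $\ell$;
\item $q_1$ and $q_2$ are smooth, and their nonempty fibers are irreducible;
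\item $q_1(U)$ avoids $T_x(\infty)$, and $q_2(U)$ avoids $T_y(\infty)$.
\end{itemize}
The image $W=q(U)$ is open. For $P\in q_1(U)$ put $D_P=q_1^{-1}(P)$. The valuation of this divisor
restricts to $\ord_P$ on $F_x$ and is trivial on $F_y$.
Let $V_1$ be the set of $P\in q_1(U)$ such that $\ord_P\circ\phi$ is nonzero on $k(x)^*$.
Define $V_2\subset q_2(U)$ in the same way. We write $\Aff(k)$ for the group of maps $a\mapsto ca+d$ with $c\in k^*$, $d\in k$.
\end{nota}

\begin{prop}
\label{prop:local}
Each $P\in V_1$ lies in $T_x(a)$ for a unique $a=\pi_1(P)\in k$. For every $g\in\Aff(k)$, the divisor $D_P$
is not in the support of $\phi(y-g(x))$, and
\begin{equation}
\label{eqn:restrict}
\phi(y-g(x))|_{D_P}=\phi(y-g(a))|_{D_P}.
\end{equation}
The support of $\phi(x-a)$ in $q_1(U)$ is $\pi_1^{-1}(a)$ for every $a\in k$.
For almost all $a$, this set is nonempty and equal to $T_x(a)$.
The same holds with $x$ and $y$ exchanged, and defines $\pi_2:V_2\to k$.
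\end{prop}

\begin{proof}
Choose $a\in k$ with $\ord_P\phi(x-a)\neq0$. The conclusion of Lemma~\ref{lemm:rigid} holds along $D_P$ for
$u=(x-a)^{\pm1}$ with a suitable sign. In particular $\ord_P\phi(1-cu)=0$ for all $c\in k^*$.
So $\ord_P\circ\phi$ is a multiple of the order at the zero of $u$. Since $P\notin T_x(\infty)$, we have $u=x-a$.
If $g$ has slope $c$, then
$$
y-g(x)=(y-g(a))\Bigl(1-u\cdot\frac{c}{y-g(a)}\Bigr),
$$
and \eqref{eqn:restrict} follows. The description of the support is now clear.
Finally, $C_1\setminus q_1(U)$ is finite. It meets only finitely many of the sets $T_x(a)$, and it contains the
support of only finitely many classes.
\end{proof}

\section{Affine structures}
\label{sect:aff}

The maps $\pi_1$ and $\pi_2$ are so far only maps of sets. We show that they are given by rational functions,
by transporting the action of $\Aff(k)$ to a curve over $l$.

\begin{defn}
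A {\em chart} for $x\in K\setminus k$ is a pair $(\iota,x')$, where $\iota:k\to l$ is a field embedding and
$x'\in F_x^\perf\setminus l$, such that
$$
T_x(a)=\{P\in C_x\,|\,x'(P)=\iota(a)\}\quad\text{for almost all } a\in k.
$$
Its {\em Frobenius twists} $(\iota^{p^j},x'^{\,p^j})$, $j\in\Z$, are also charts.
\end{defn}

\begin{lemm}
\label{lemm:unique}
Any two charts for $x$ are Frobenius twists of each other. In particular, $x'$ is determined by $\iota$.
\end{lemm}

\begin{proof}
Let $(\iota',x')$ and $(\iota'',x'')$ be charts. Apply Lemma~\ref{lemm:graph} to the image of $(x',x'')$ in $\P^1\times\P^1$.
After a twist, we get $x''=\gamma(x')$ with $\gamma\in{\rm PGL}_2(l)$, and $\iota''(a)=\gamma(\iota'(a))$ for almost all $a$.
Hence $\gamma\,\iota'(h)\,\gamma^{-1}=\iota''(h)$ for all $h\in\Aff(k)$.
Comparing the fixed points of a translation, and of homotheties centered at $0$ and at $1$, we see that $\gamma$ fixes
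$\infty$, $0$ and $1$. So $\gamma$ is the identity, and $\iota'=\iota''$.
\end{proof}

\begin{prop}
\label{prop:chart}
If $F_x\neq F_y$, then there are charts $(\iota,x')$ for $x$ and $(\iota,y')$ for $y$ with the same $\iota$.
They can be chosen so that, for almost all $d\in k$, the support of $\phi(x+y-d)$ on $U$ contains a prime
divisor along which $x'+y'=\iota(d)$.
\end{prop}

\begin{proof}
For $\Ga\subset C_1\times C_2$, write $\Ga(P)=\{Q\,|\,(P,Q)\in\Ga\}$. We use the same notation for other correspondences.

\step{1}
For $g\in\Aff(k)$, let $Z_g\subset U$ be the support of $\phi(y-g(x))$. Let $P\in V_1$.
By the choice of $U$, the support on $D_P$ of the right side of \eqref{eqn:restrict} is
$$
q^{-1}\bigl(\{P\}\times\pi_2^{-1}(g\pi_1(P))\bigr).
$$
The support of the left side is contained in $Z_g\cap D_P$. For almost all $P$ it equals $Z_g\cap D_P$, because the components
of $Z_g$ then cut $D_P$ in divisors without common components and with multiplicities prime to $\ell$.

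In particular, no component of $Z_g$ dominates $C_1\times C_2$. Discard the components that are fibers of $q_1$ or $q_2$.
By Proposition~\ref{prop:local}, these do not lie over $V_1$ or $V_2$, respectively.
Let $\Ga_g$ be the closure of the image under $q$ of the remaining components. It is a curve, possibly empty,
whose components dominate both factors. We have shown:
\begin{itemize}
\item[(A)] if $(P,Q)\in W\cap(V_1\times V_2)$ and $\pi_2(Q)=g\pi_1(P)$, then $(P,Q)\in\Ga_g$;
\item[(B)] for almost all $P\in V_1$, we have $\Ga_g(P)\subset\pi_2^{-1}(g\pi_1(P))$.
\end{itemize}
Since $y-g(x)$ is a constant multiple of $x-g^{-1}(y)$, (B) also holds with the two factors exchanged.

Call $b\in k$ {\em bad} for $P\in V_1$ if $\pi_2^{-1}(b)$ is empty or contains a point $Q$ with $(P,Q)\notin W$.
The complement of $W$ is closed and does not contain $\{P\}\times C_2$. So there is an $m$, independent of $P$,
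such that at most $m$ values are bad for $P$. By (A), $\Ga_g\neq\emptyset$ whenever $g\pi_1(P)$ is not bad for some $P\in V_1$.

\step{2}
Choose distinct translations $g_0,\dots,g_{2m}$ and put
$$
R=\{(P,P')\in C_1\times C_1\,|\,\Ga_{g_i}(P)\cap\Ga_{g_i}(P')\neq\emptyset\text{ for some } i\}.
$$
This is a closed subset, finite over both factors. If $P,P'\in\pi_1^{-1}(a)$, then some $g_i(a)$ is bad for neither point,
and (A) gives $(P,P')\in R$. Thus $R$ contains the diagonal. Applying (B) in both directions, we find
$$
R(P)=\pi_1^{-1}(\pi_1(P))\quad\text{for almost all } P\in V_1.
$$

After a purely inseparable base change, the reduced generic fiber of $R\to C_1$ is \'etale.
Hence $P\mapsto R(P)$ agrees generically, up to a power of Frobenius, with a morphism from $C_1$ to a symmetric power of $C_1$.
Normalizing its image, we obtain a finite morphism $r_1:C_1\to\bar C_1$ onto a smooth projective curve such that
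$$
r_1(P)=r_1(P')\iff R(P)=R(P')
$$
for $P,P'$ outside a finite set. Since $P'\in R(P')$, it follows that
$$
\pi_1^{-1}(a)=r_1^{-1}(\theta_1(a))
$$
for an injective map $\theta_1$ from a cofinite subset of $k$ to $\bar C_1$.
In the same way we obtain $r_2:C_2\to\bar C_2$ and $\theta_2$.

\step{3}
Suppose that $\Ga_g\neq\emptyset$. By (B) and Lemma~\ref{lemm:graph}, its image in $\bar C_1\times\bar C_2$ is the graph
of a perfect isomorphism $\gamma_g$, and
$$
\gamma_g(\theta_1(a))=\theta_2(ga)\quad\text{for almost all } a.
$$
Given $h\in\Aff(k)$, Step 1 provides a translation $g$ such that $\Ga_g$ and $\Ga_{gh}$ are both nonempty.
The perfect automorphism $\rho(h)=\gamma_g^{-1}\gamma_{gh}$ of $\bar C_1$ satisfies
$\rho(h)\theta_1(a)=\theta_1(ha)$ for almost all $a$. This property determines $\rho(h)$, so $\rho$ is independent
of the choices and is an injective homomorphism.

The group $\Aff(k)$ is generated by its point stabilizers, which are divisible.
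It therefore has no nonzero homomorphism to $\Z$ and no proper subgroup of finite index.
So $\rho$ takes values in $\Aut(\bar C_1)$. As $\Aff(k)$ is not abelian, $\bar C_1$ has genus zero.

\step{4}
The Zariski closure of the image of $\rho$ is connected and solvable, so it fixes a point of $\bar C_1$.
Choose a coordinate $z$ with its pole at this point. Translations are commutators, so $\rho$ sends
$a\mapsto a+d$ to $z\mapsto z+\iota(d)$, where $\iota:k\to l$ is additive and injective. Scale $z$ so that $\iota(1)=1$.
Let $\chi(c)$ be the slope of the image of $a\mapsto ca$. Conjugation gives $\iota(cd)=\chi(c)\iota(d)$.
Hence $\chi=\iota$ on $k^*$, and $\iota$ is a field embedding. The images of the maps $a\mapsto ca$ commute and have slope $\neq1$
for $c\neq1$, so they have a common finite fixed point. Translate $z$ so that this point is $0$.
Then $\rho(h)=\iota(h)$, where $\iota$ is applied to the coefficients of $h$.

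\step{5}
Let $a$ be in the domain of $\theta_1$. Choose $P\in\pi_1^{-1}(a)$, a value $b$ that is not bad for $P$, and $Q\in\pi_2^{-1}(b)$.
By (A), $\gamma_g(\theta_1(a))=r_2(Q)$ for {\em every} $g$ with $ga=b$.
So $\theta_1(a)$ is fixed by $\rho(h)$ for every $h$ that fixes $a$. This leaves only
$z(\theta_1(a))\in\{\iota(a),\infty\}$, and the value $\infty$ occurs at most once.
Therefore $x'=z\circ r_1$ gives a chart $(\iota,x')$.

Choose $g$ with $\Ga_g\neq\emptyset$, and put $y'=\iota(g)\circ z\circ\gamma_g^{-1}\circ r_2$.
By Step 3, $(\iota,y')$ is a chart for $y$, and $y'=\iota(g')(x')$ holds on $\Ga_{g'}$ for every $g'\in\Aff(k)$.
For $g'(a)=d-a$, the curve $\Ga_{g'}$ is nonempty for almost all $d$, by Step 1. This proves the last assertion.
\end{proof}

\section{Boundedness: surfaces}
\label{sect:surf}

In this section we assume hypothesis (b) of Theorem~\ref{thm:main} and prove that $\Psi$ is bounded.

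\begin{nota}
All characters in this section take values in $\F_\ell$. For a valuation $v$, let $\I_v\subset\D_v$ be the spaces of characters
vanishing on the units and on the principal units, respectively. For divisorial $v$ we have $\D_v/\I_v=\Hom(Kv^*,\F_\ell)$,
and $C_v$ is the smooth projective curve with function field $Kv$. The same notation applies to $L$.

Let $\psi$ be the dual of $\phi$. Its kernel has finite dimension $\kappa$, since $\Psi$ has finite kernel and cokernel.
By \eqref{eqn:res}, $\psi(w)$ commutes with $\psi(\D_w)$ for every divisorial valuation $w$ of $L$.
\end{nota}

We use the basic theorem on commuting pairs, in the following form.

\begin{thm}[see \cite{T17}]
\label{thm:cp}
Let $M$ be a field. Let $\alpha,\tau\in\Hom(M^*,\F_\ell)$ be a commuting pair, both vanishing on $-1$.
Then there is a valuation $v$ of $M$ such that $\alpha,\tau\in\D_v$ and
$\langle\alpha,\tau\rangle/(\langle\alpha,\tau\rangle\cap\I_v)$ is cyclic.
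\end{thm}

Every valuation of $K$ is trivial on $k$, because $k^*$ is torsion. So a nontrivial valuation $v$ either is divisorial, or
has residue field $k$, in which case $\D_v=\I_v$ has dimension $\le2$.
By the approximation theorem, $\D_v\cap\D_{v'}=0$ for independent valuations $v,v'$.

\begin{lemm}
\label{lemm:centr}
Let $\alpha\neq0$ be a character of $K^*$ that commutes with infinitely many characters.
Then $\alpha$ spans $\I_v$ for a divisorial valuation $v$, and every character commuting with $\alpha$ lies in $\D_v$.
\end{lemm}

\begin{proof}
Let $\tau\notin\langle\alpha\rangle$ commute with $\alpha$. By Theorem~\ref{thm:cp}, $\alpha,\tau\in\D_v$ for a nontrivial $v$.
Coarsening enlarges $\D_v$, so we may assume that $v$ has rank one. Distinct valuations of rank one are independent, and $\alpha\neq0$,
so $v$ does not depend on $\tau$. Hence $\D_v$ is infinite and $v$ is divisorial.
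Commuting elements of $\D_v$ induce commuting characters of the one-dimensional field $Kv$, and these are linearly dependent
by Theorem~\ref{thm:cp}. If $\alpha\notin\I_v$, all $\tau$ would therefore lie in a plane.
\end{proof}

Let $w$ be a divisorial valuation of $L$ with $\psi(w)\neq0$. By the lemma there is a divisorial valuation $v$ of $K$ with
$\psi(\I_w)=\I_v$ and $\psi(\D_w)\subset\D_v$. The induced map $\bar\psi:\D_w/\I_w\to\D_v/\I_v$ has kernel of dimension $\le\kappa$.
Its dual $\bar\phi:Kv^*/\ell\to Lw^*/\ell$ satisfies $\bar\phi(f|_v)=\phi(f)|_w$ whenever $\ell$ divides $v(f)$.

\begin{lemm}
\label{lemm:genus}
We have $2\,{\mathsf g}(C_w)\le2\,{\mathsf g}(C_v)+\kappa$, where $\mathsf g$ is the genus.
If $f\in Kv^*/\ell$ has $r$ points in its support, then $\bar\phi(f)$ has at most $r+\kappa$.
\end{lemm}

\begin{proof}
Let $P\in C_w$. Realize $C_w$ as a smooth curve $t=0$ on a smooth surface, with local coordinates $t,z$ at $P$.
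Let $w_j$ be the monomial divisorial valuation with $w_j(t)=j\ell$ and $w_j(z)=1$.
Modulo $\ell$, the $w_j$ converge to an element $\delta\in\D_w$ that induces $\ord_P$.

By Lemma~\ref{lemm:centr}, $\psi(w_j)\in\I_{v_j}$ for some valuations $v_j$. The limit of their valuation rings along a nonprincipal
ultrafilter defines a valuation $v'$ with $\psi(\delta)\in\I_{v'}$. If $v'$ is trivial or independent of $v$, then $\psi(\delta)=0$.
Otherwise $v'$ refines $v$. In all cases
$$
\bar\psi(\ord_P)=m_P\,\ord_{\pi(P)}
$$
for some $m_P\in\F_\ell$ and $\pi(P)\in C_v$. Any finite set of the characters $\ord_P$ is linearly independent. So the preimage under $\pi$ of
$r$ points has at most $r+\kappa$ elements, which proves the second claim.

For $Q\in C_v$, put $c(Q)=\sum_{\pi(P)=Q}m_P$. Principal divisors on $C_w$ have degree zero, so $\sum_Qc(Q)\,\ord_Q(f)=0$ for all $f\in Kv^*$.
Every divisor of degree zero on $C_v$ is principal modulo $\ell$, so $c$ is constant.
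Since $\bar\psi$ has finite kernel, almost all $P$ have $m_P\neq0$ and are alone in their fiber. Hence $c\neq0$, and every $Q$ is the image of a point with $m_P\neq0$.
It follows that $f$ has empty support whenever $\bar\phi(f)$ does.
The classes with empty support form a space of dimension $2\mathsf g$, and the cokernel of $\bar\phi$ has dimension $\le\kappa$.
This gives the first claim.
\end{proof}

\begin{lemm}
\label{lemm:uniform}
Fix $x\in K\setminus k$ and finitely many $f_i\in K^*$. As $v$ ranges over the divisorial valuations that are nontrivial on $k(x)$,
the genus of $C_v$ is bounded. So is the size of the support of $f_i|_v$, for those $i$ with $\ell\,|\,v(f_i)$.
\end{lemm}

\begin{proof}
Choose a smooth projective model on which $x$ is a morphism and the divisors of the $f_i$ lie in a simple normal crossings divisor $\Delta$.
If the center of $v$ is a curve, it is a component of a fiber of $x$. Its genus and its intersection with the components of $\Delta$ are then bounded.
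Otherwise $v$ is reached by successively blowing up its centers. Then $C_v$ is the last exceptional curve. It is rational, and it meets the other
components of the total transform of $\Delta$ in at most two points.
\end{proof}

\begin{prop}
\label{prop:surf}
In case {\rm (b)} of Theorem~\ref{thm:main}, $\Psi$ is bounded.
\end{prop}

\begin{proof}
Let $s_1,s_2$ be a separating transcendence basis of $L/l$, and put $s_3=s_1+s_2$.
Let $Y$ be the normalization of $\P^1\times\P^1$ in $L$, polarized by the pullback of ${\mathcal O}(1,1)$.
Since $\phi$ has finite cokernel, for each $i\le3$ there are distinct $b_{i0},\dots,b_{i5}\in l$ and elements $f_{ij}\in K^*$ with
$$
\phi(f_{ij})=(s_i-b_{ij})/(s_i-b_{i0}),\qquad j=1,\dots,5.
$$

Fix $x\in K\setminus k$. Let $D\in S_x$ lie neither in the poles of the $s_i$ nor in the ramification locus of $Y\to\P^1\times\P^1$.
This excludes finitely many $D$. The differentials of $s_1|_D$ and $s_2|_D$ do not both vanish.
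So at least two of the three functions $s_i|_D$ define separable maps $C_w\to\P^1$, where $w=w_D$.
Let $s_i|_D$ be one of them, of degree $d$.

The valuation $v$ attached to $w$ is nontrivial on $k(x)$, and $\ell$ divides $v(f_{ij})$.
By Lemmas~\ref{lemm:genus} and~\ref{lemm:uniform}, there is a constant $c$, independent of $D$, which bounds both ${\mathsf g}(C_w)$ and the
number of points over $b_{i0},\dots,b_{i5}$ with ramification index prime to $\ell$.
The other points over these six values have index $\ge2$, so there are at most $3d$ of them. Hurwitz' formula gives
$$
2c-2\ge-2d+6d-(c+3d)=d-c.
$$
Thus two of the $s_i|_D$ have bounded degree, and so does the third, which is their sum or difference.
Hence $\deg D=\deg(s_1|_D)+\deg(s_2|_D)$ is bounded.
\end{proof}

\section{Countable fields}
\label{sect:wild}

This section proves Theorem~\ref{thm:wild}. Here $\La=\Z/N$, the field $k$ is countable, $K$ and $L$ have dimension $\ge2$,
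and $Y$ is a normal projective model of $L$ with an ample line bundle. For residues, norms and the Merkurjev--Suslin theorem, see \cite{GS}.
A commuting pair $(\gamma,\delta)$ in $\G^a_K$ is the same as a pair for which
$$
\{f,g\}\mapsto\gamma(f)\delta(g)-\gamma(g)\delta(f)
$$
defines a homomorphism $\gamma\wedge\delta:K_2(K)/N\to\La$.

\begin{lemm}
\label{lemm:pairs}
There is a sequence of commuting pairs $(\gamma_n,\delta_n)$ in $\G^a_K$, with $\gamma_n\to0$, such that the common kernel of
the maps $\gamma_n\wedge\delta_n$ is finite.
\end{lemm}

\begin{proof}
Let $E_1,E_2,\dots$ be the prime divisors of a smooth model $X$ of $K$. Let $H_i\subset k(E_i)^*/N$ be the finite group of classes with
empty support on the smooth locus of $E_i\setminus\bigcup_{j<i}E_j$. For each $i$, choose a nonempty finite set of characters $\chi$ of $k(E_i)^*$ that separates $H_i$.
List all the pairs $(\ord_{E_i},\chi(\,\cdot\,|_{E_i}))$. They commute, and their first members tend to $0$.
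The associated homomorphism is, up to sign, $\chi$ composed with the residue along $E_i$.

Suppose that a class in $K_2(K)/N$ has a nonzero residue on $X$, and let $E_i$ be the last divisor where this happens.
The sum of the iterated residues at any point of codimension two is zero. So the residue along $E_i$ lies in $H_i$, and one of our pairs detects it.
The common kernel thus consists of classes unramified on $X$. By the Merkurjev--Suslin theorem and purity, these form a quotient of the finite group $H^2(X,\mu_N)$.
\end{proof}

\begin{lemm}
\label{lemm:norm}
Let $h_1,\dots,h_r\in L^*$. There are prime divisors $D\subset Y$ of arbitrarily large degree and elements $c\in L^*$ with
$$
w_D(c)=1\quad\text{and}\quad\{c,h_i\}=0\ \text{ in } K_2(L)/N\ \text{ for all } i.
$$
If $h\in L^*/N$ has order $N$ modulo the $h_i$, we can also require that $h|_D$ has order $N$.
\end{lemm}

\begin{proof}
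Let $\tilde Y$ be the normalization of $Y$ in $M=L(h_1^{1/N},\dots,h_r^{1/N})$. Let $\tilde D$ be a general member of a high multiple of the polarization, pulled back to $\tilde Y$.
It is a prime divisor, and no nontrivial element of ${\rm Gal}(M/L)$ preserves it. Its image $D\subset Y$ therefore splits completely in $M$ and has the same degree as $\tilde D$.
By Bertini's theorem, the preimage of $\tilde D$ in the degree $N$ cover given by $M(h^{1/N})$ is irreducible. So $h|_D$ has order $N$.

Choose $u\in M^*$ of order one along $\tilde D$ and of order zero along its other conjugates. Let $c$ be the norm of $u$ to $L$.
Then $w_D(c)=1$, and $\{c,h_i\}$ is the norm of $\{u,h_i\}$, which is zero in $K_2(M)/N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wild}]
Let $f_1,f_2,\dots$ be a basis of the free $\La$-module $K^*/N$, with coordinate functions $f_n^*\in\G^a_K$.
With the pairs of Lemma~\ref{lemm:pairs}, put
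$$
t_{ni}=\delta_n(f_i),\qquad e_n=\delta_n-\sum_{i\le n}t_{ni}f_i^*.
$$
Then $e_n$ vanishes on $f_1,\dots,f_n$, so $e_n\to0$.

Using Lemma~\ref{lemm:norm}, choose elements $a_1,b_1,c_1,a_2,b_2,c_2,\dots$ of $L^*$ in this order, each with an attached prime divisor.
Each element has order one along its own divisor, all earlier elements are units there, and the degrees of the divisors tend to infinity.
In particular, the elements are linearly independent in $L^*/N$. Call two classes orthogonal if their symbol vanishes in $K_2(L)/N$. We require:
\begin{itemize}
\item $a_n$ and $b_n$ are orthogonal to all earlier elements;
\item $c_n$ is orthogonal to $a_i-t_{ni}b_n$ for $i\le n$, and to $b_i$ and $c_i$ for $i<n$;
\item $b_n$ has order $N$ on the divisor attached to $c_n$.
\end{itemize}
The last condition can be imposed because $b_n$ has order $N$ modulo the classes in the second.
The symbols $\beta_n=\{c_n,b_n\}$ are linearly independent: along the divisor attached to $c_n$, the residue of $\beta_n$ has order $N$ and the residues of the earlier symbols vanish.

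Define an injective homomorphism $\phi_N:K^*/N\to L^*/N$ by the finite sum
$$
\phi_N(f)=\sum_n\bigl(f_n^*(f)\,a_n+e_n(f)\,b_n+\gamma_n(f)\,c_n\bigr).
$$
The orthogonality relations give $\{c_n,\phi_N(g)\}=\delta_n(g)\beta_n$, and hence
$$
\{\phi_N(f),\phi_N(g)\}=\sum_n\bigl(\gamma_n(f)\delta_n(g)-\gamma_n(g)\delta_n(f)\bigr)\beta_n.
$$
This vanishes for $g=1-f$. So $\phi_N$ induces a map $K_2(K)/N\to K_2(L)/N$, whose kernel is finite by Lemma~\ref{lemm:pairs}.
The dual $\Psi$ of $\phi_N$ is therefore a surjective morphism of fans.

If $\phi_N(f)$ is nonzero modulo $\ell$, consider the last element of our sequence that occurs in it with a unit coefficient.
The divisor attached to this element lies in the support of $\phi_N(f)$ modulo $\ell$.
For $x\in K\setminus k$, it follows that $S_x$ contains divisors of arbitrarily large degree.
If $\Psi$ were degenerate or geometric, the image of $k(x)^*$ would lie in a curve subfield. This contradicts Proposition~\ref{prop:curve}.
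\end{proof}

\section{Proof}
\label{sect:proof}

We now assemble the preceding results. The central statement holds for all $k$ and $\La$.

\begin{thm}
\label{thm:crit}
An open morphism of fans $\Psi$ is degenerate or geometric if and only if it is bounded.
If it is geometric and not degenerate, then $\iota$ is unique up to a power of Frobenius.
\end{thm}

\begin{proof}
Necessity follows from Proposition~\ref{prop:curve}. Assume that $\Psi$ is bounded.

\step{1}
The fields $F_x$ exist by Proposition~\ref{prop:curve}. If they all coincide, then $\Psi$ is degenerate by Lemma~\ref{lemm:levels}.
So assume that $F_{x_0}\neq F_{y_0}$ for some $x_0,y_0$.

\step{2}
By Proposition~\ref{prop:chart}, $x_0$ and $y_0$ have charts with a common embedding $\iota:k\to l$.
For any $x\in K\setminus k$, the field $F_x$ differs from $F_{x_0}$ or from $F_{y_0}$.
By Proposition~\ref{prop:chart} and Lemma~\ref{lemm:unique}, $x$ has a unique chart of the form $(\iota,x')$.
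Setting $\iota(x)=x'$ extends $\iota$ to a map $K\to L^\perf$.

For $\gamma\in{\rm PGL}_2(k)$ we have $T_{\gamma(x)}(\gamma(a))=T_x(a)$. By uniqueness of charts,
$\iota(\gamma(x))=\iota(\gamma)(\iota(x))$. In particular,
$$
\iota(x+a)=\iota(x)+\iota(a)\ \text{ for } a\in k,\qquad \iota(x^{-1})=\iota(x)^{-1}.
$$

\step{3}
We show that $\iota$ is additive. First let $F_x\neq F_y$, and put $z=x+y$.
By Proposition~\ref{prop:chart}, for almost all $d\in k$ there is a prime divisor $Z_d\subset U$ in the support of $\phi(z-d)$
along which $\iota(x)+\iota(y)=\iota(d)$. These divisors are pairwise distinct.
By Proposition~\ref{prop:local}, applied to $z$, the support of $\phi(z-d)$ on $C_z$ lies in the union of $T_z(d)$ and a fixed finite set.
Only finitely many prime divisors of $U$ lie over that finite set. So $\iota(z)=\iota(d)$ along $Z_d$ for almost all $d$.
The function $\iota(z)-\iota(x)-\iota(y)$ vanishes along infinitely many prime divisors, and is therefore zero.

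Note that $F_x^\perf$ is the algebraic closure of $l(\iota(x))$ in $L^\perf$. By the case just proved, the fields attached to
$x_0$, $y_0$ and $x_0+y_0$ are pairwise distinct. Now let $F_x=F_y$. Choose $t$ such that $F_t$ differs from $F_x$, and also from $F_{x+y}$ if $x+y\notin k$.
Then $\iota(y+t)=\iota(y)+\iota(t)$ shows that $F_{y+t}\neq F_x$. Hence
$$
\iota(x+y)+\iota(t)=\iota(x+y+t)=\iota(x)+\iota(y)+\iota(t).
$$

\step{4}
By Hua's theorem \cite[Theorem 1.15]{Ar}, an additive map of fields that preserves $1$ and inverses is a field embedding.
So $\iota$ is one. Since $K/k$ is finitely generated, a Frobenius twist of $\iota$ maps $K$ into $L$. We replace $\iota$ by this twist.

\step{5}
We claim that $\phi_N(f)$ is a multiple of the class of $\iota(f)$, for every $f\in K\setminus k$.
Let $h\in L^*$ represent $\phi_N(f)$. Choose $y$ with $F_y\neq F_f$, and put
$$
s=\iota(f)^{1/N},\qquad L_1=L(s),\qquad L_2=L_1(h^{1/N}).
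$$
For $b\in k$, let $z_b=f\cdot(y-b)^N$ and $t_b=s\iota(y)-\iota(b)s$, so that $t_b^N=\iota(z_b)$.
By Lemma~\ref{lemm:levels}, $\phi_N(f)=\phi_N(z_b)$ lies in $F_{z_b}^*/N$.
Thus $L_2$ is generated over $L_1$ by an element that is algebraic over $l(t_b)$.
The elements $s\iota(y)$ and $s$ are algebraically independent over $l$. By Lemma~\ref{lemm:bertini}, for almost all $b$
this generator is purely inseparable over $l(t_b)\subset L_1$. Since $L_2/L_1$ is separable, $L_2=L_1$.
The claim follows by Kummer theory.

\step{6}
By Step 5, the image of $\iota(K^*)$ in $L^*/\ell$ is infinite. Fix $f_0$ with $\iota(f_0)$ nonzero modulo $\ell$, and write
$\phi_N(f_0)=\epsilon_N\iota(f_0)$. Given $f\in K^*$, choose $g\in K^*$ such that the class of $\iota(g)$ in $L^*/N$ has order $N$ and
spans a subgroup meeting $\langle\iota(f),\iota(f_0)\rangle$ trivially. Comparing Step 5 for $g$, $fg$ and $f_0g$ gives
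$\phi_N(f)=\epsilon_N\iota(f)$. The $\epsilon_N$ are compatible and define $\epsilon\in\La$.
This is a unit because $\phi\neq0$. So $\Psi$ is geometric.

\step{7}
Suppose that $\Psi$ is not degenerate and is given by a pair $(\epsilon,\iota)$. Then $\iota(k)\subset l$, since $k^*$ is divisible and $L^*/l^*$ is free.
For $x\in K\setminus k$, openness gives $\iota(x)\notin l$, and $F_x$ is the algebraic closure of $l(\iota(x))$ in $L$.
Almost all ramification indices of $\iota(x):C_x\to\P^1$ are prime to $\ell$, so $(\iota|_k,\iota(x))$ is a chart for $x$.
By Lemma~\ref{lemm:unique}, $\iota|_k$ is unique up to a Frobenius twist, and it determines $\iota$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lemm:ac} and Proposition~\ref{prop:surf}, $\Psi$ is bounded, so Theorem~\ref{thm:crit} applies.

It remains to finish case (b). Restriction to a curve subfield of $L$ has infinite kernel, so $\Psi$ is not degenerate.
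Identify $K$ with $\iota(K)$, and choose $x,y\in K$ algebraically independent over $l$.
For $c\in l\setminus k$, extend the valuation of $l(x,y)$ along $x=c$ to $L$. It is trivial on $k(x,y)$, hence on $K$, so it lies in the kernel of $\Psi$.
As this kernel is finite, $l=k$, and $L/K$ is finite.

Let $M$ be the separable closure of $K$ in $L$, so that $\G^a_L=\G^a_M$. As in the proof of Lemma~\ref{lemm:norm},
infinitely many divisorial valuations of $K$ split completely in $M$. If $M\neq K$, the differences of two extensions of such valuations give
infinitely many elements of the kernel of $\Psi$. Hence $M=K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:abs}]
Choose $\ell$ different from both characteristics, and take $\La=\F_\ell$.
For a finite separable extension $K'/K$, let $L'$ be the fixed field of $\Theta^{-1}(G_{K'})$.
The induced map $\Psi':\G^a_{L'}\to\G^a_{K'}$ is open. It is a morphism of fans, because $\Theta$ respects cup products and
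$K_2/\ell=H^2$ by the Merkurjev--Suslin theorem. So Theorem~\ref{thm:main} applies to every $\Psi'$. Let $\Psi$ be the map for $K'=K$.

Suppose that $\Psi$ is not degenerate, with embedding $\iota$. By Lemma~\ref{lemm:two}, no $\Psi'$ is degenerate, and neither is its composite with $\G^a_{K'}\to\G^a_K$.
By uniqueness, exactly one Frobenius twist $\iota'$ of the embedding attached to $\Psi'$ extends $\iota$. It takes values in $L'$, since $K'/K$ is separable.
Uniqueness also shows that the $\iota'$ are compatible, and that $g\circ\iota'\circ\Theta(g)^{-1}=\iota'$ when $K'/K$ is Galois and $g\in G_L$.
Their union is the required embedding.

Suppose that $\Psi$ factors through $\G^a_F$. If some $\Psi'$ were not degenerate, its embedding would map $K$ to a field containing two elements
algebraically independent over $l$, contrary to Lemma~\ref{lemm:two}. So each $\Psi'$ is degenerate, and by the same lemma it factors through the algebraic closure of $F$ in $L'$.
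Let $H$ be the image under $\Theta$ of the kernel of $G_L\to G_F$. We have shown that for every open subgroup $G'\subset G_K$,
every continuous character $G'\to\F_\ell$ vanishes on $H\cap G'$.

If $h\in H$ generated a nontrivial pro-$\ell$ group, we could choose an open normal subgroup $G''\not\ni h$ of $G_K$, and
$G'=\langle h\rangle G''$ would have a character that is nonzero on $h$. So $H$ has order prime to $\ell$.
On the other hand, $H$ is a closed normal subgroup of $\Theta(G_L)$, which is the absolute Galois group of a Hilbertian field.
By Weissauer's theorem \cite[Theorem 13.9.1]{FJ}, every proper open subgroup of $H$ is again the absolute Galois group of a Hilbertian field,
and so has a quotient of order $\ell$. Therefore $H=1$, and $\Theta$ factors through $G_F$.
\end{proof}

\end{document}
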